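\documentclass[12pt]{amsart}
\usepackage{fullpage,amsfonts,amsmath,amssymb}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\hr}{\mathfrak{h}^{\text{reg}}}
\newcommand{\ep}{\epsilon}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}

\title{An extremal property of Gordon's quotient ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $W$ be an irreducible finite Coxeter group with reflection representation $\h$ and Coxeter number $h$. We prove that on any finite dimensional $W$--stable quotient ring of $\C[\h\oplus\h^*]$ the average trace of a reflection is at least $-1/(h+1)$ times the dimension, and that Gordon's ring is the only non--zero quotient attaining this bound. We also restrict the representations in which the defining equations of that ring can lie. For the symmetric group only invariants remain, which gives Haiman's theorem on diagonal coinvariants without the Hilbert scheme.
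\end{abstract}
\maketitle

\section{Introduction}
\subsection{}
Let $W$ be an irreducible finite Coxeter group of rank $n$, with reflection representation $\h$, Coxeter number $h$ and $N=nh/2$ reflections. If a polynomial on $\h$ changes sign under a reflection $s_\alpha$, it is divisible by $\alpha$. Consequently $s_\alpha$ has non--negative trace on every finite dimensional $W$--stable quotient ring of $\C[\h]$. On the classical coinvariant ring $\C[\h]^{co W}$, which affords the regular representation, the trace is zero.

\subsection{}
Negative traces appear as soon as $\h$ is replaced by $\h\oplus\h^*$. The best known example is the ring of diagonal coinvariants
$$D_W=\frac{\C[\h\oplus\h^*]}{\langle\C[\h\oplus\h^*]^W_+\rangle}.$$
Haiman conjectured in \cite{haiman} that $D_W$ has a natural quotient of dimension $(h+1)^n$. For the symmetric group he proved, using the Hilbert scheme of points in the plane, that $D_W$ itself has this dimension, \cite{haiman2}. For general $W$, Gordon constructed such a quotient $R_W$ by degenerating a simple module for a rational Cherednik algebra, \cite{gordon}. Writing $\ep$ for the sign character, its character is
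\begin{equation}\label{char}
\tr(w,R_W)=\ep(w)(h+1)^{\dim\ker(1-w)}.
\end{equation}
Outside type $A$ the ring $D_W$ can be larger than $R_W$, \cite{haiman,AG}.

\subsection{}
This construction does not say what distinguishes $R_W$ among the quotients of the polynomial ring. Nor does it show that anything larger is impossible: even in type $A$ it yields only $\dim D_W\geq(h+1)^n$. Griffeth has recently singled out two problems here, to explain why the method works and to obtain more than lower bounds from Cherednik algebras, \cite[Section 1.2]{griffeth}.

\subsection{}\label{main}
We give an answer to both. Our main theorem characterises $R_W$ by an inequality in commutative algebra, and constrains its equations.
\begin{thm}
Let $W$ be an irreducible finite Coxeter group. Let $I$ be a proper $W$--stable ideal of finite codimension in $\C[\h\oplus\h^*]$, and let $V$ be the quotient ring. Let $I_W$ be the ideal defining $R_W$.
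\begin{enumerate}
\item We have
$$\frac1N\sum_{\alpha\in R_+}\tr(s_\alpha,V)\ \geq\ -\frac{\dim V}{h+1}.$$
\item Equality holds if and only if $I=I_W$.
\item Let $\chi$ be an irreducible representation occurring among the minimal generators of $I_W$. Then for every real vector $\xi\in\h$ the element
$$\sum_{\alpha\in R_+}\alpha(\xi)^2\Big(\frac1{h+1}+s_\alpha\Big)$$
acts on $\chi$ with non--negative eigenvalues.
\end{enumerate}
\end{thm}
Here $R_+$ is a set of positive roots, all of the same length. The ideal $I$ is not assumed to be homogeneous, or to contain the invariants. In particular $R_W$ is the only quotient ring with character (\ref{char}), so Haiman's conjecture has a unique solution.

For $W=\mathfrak S_h$ part (1) says that the $(\pm1)$--eigenspaces of a transposition satisfy $h\dim V^-\leq(h+2)\dim V^+$. In this case only the trivial representation passes the test in (3). Thus $D_W=R_W$, and we obtain a new proof of Haiman's theorem, Corollary \ref{typeA}.

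\subsection{}
Here is an outline of the argument. Inequality (1) is a semistability statement. The ring $\C[\h]\otimes\C[\h^*]^{co W}$ is the fibre at the origin of a family $P$ of modules for the Cherednik algebras $\bH(t,c)$, with $(t,c)$ running over a plane. We filter $P$ by the eigenvalues of an Euler operator, ordered by their size near $(1,1)$. Away from the origin the layers are standard or costandard modules, and these are easily seen to be semistable.

The difficulty lies at the origin. There we truncate the layers to finite dimensional quiver representations and prove a quartic trace identity. The identity shows that a polystable commutative representation with the right character is a Cherednik module in disguise, and is therefore unique. This rigidity lets semistability extend across the origin, since a polynomial in two variables has no isolated zero. A comparison of subobjects with quotients at an irrational parameter then shows that the filtration is flat. The inequality follows on letting $c$ tend to $1+1/h$.

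\subsection{}
We do not determine $\dim D_W$ outside type $A$. Non--trivial representations can pass the test in (3). One example is the linear character of $W(B_n)$, $n\geq2$, which is trivial on $\mathfrak S_n$ and is $-1$ on the sign changes.

\subsection{}
Section 2 collects what we need about Cherednik algebras and introduces $P$. Section 3 treats stability and contains the trace identity. The filtration is constructed in Section 4, and Theorem \ref{main} is deduced in Section 5.

\subsection{}
The passage between commuting operators and Cherednik modules is the hyperk\"ahler rotation familiar from non--abelian Hodge theory, \cite{simpson}. Griffeth introduced it for finite dimensional Cherednik modules and used it to reprove the $n!$ theorem, \cite{griffeth}; see also \cite{nah}. Lemma \ref{rotation} extends his trace identity to truncations of infinite dimensional modules, where a boundary term has to be controlled. The positivity argument for (3), and the calculation with contents in Corollary \ref{typeA}, are adapted from the same paper. The projectivity proved in Lemma \ref{selfdual} is a case of Losev's theorem on totally aspherical parameters, \cite{losev}. A different description of a module of dimension $(h+1)^n$, through Procesi sheaves and affine Springer fibres, was given for Weyl groups by Boixeda Alvarez and Losev, \cite{BL}.

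\section{Rational Cherednik algebras}
\subsection{}
Let $x_1,\ldots,x_n$ and $y_1,\ldots,y_n$ be dual real orthonormal bases of $\h^*$ and $\h$. Normalise the roots by $(\alpha,\alpha)=2$ and write $\alpha=\sum\alpha_ix_i$. Then $\sum_{\alpha\in R_+}\alpha(\xi)^2=h(\xi,\xi)$. Put
$$z=\sum_{\alpha\in R_+}s_\alpha,\qquad e=\frac1{|W|}\sum_{w\in W}w,\qquad\delta=\prod_{\alpha\in R_+}\alpha.$$
The central element $z$ acts on each irreducible representation by an integer in $[-N,N]$, and the value $-N$ occurs only on $\ep$. We write $B=\C[\h\oplus\h^*]$, $\m_x=\C[\h]^W_+$ and $\m_y=\C[\h^*]^W_+$.

Let $S=\C[\bt,\bc]$ and $\n=(\bt,\bc)$. The rational Cherednik algebra $\bH$ is the quotient of $S\otimes T(\h\oplus\h^*)\ast W$ by the relations
$$[x_i,x_k]=0=[y_i,y_k],\qquad[y_i,x_k]=\bt\,\delta_{ik}+\bc\sum_{\alpha\in R_+}\alpha_i\alpha_ks_\alpha.$$
Multiplication identifies $S\otimes\C[\h]\otimes\C W\otimes\C[\h^*]$ with $\bH$, \cite[Theorem 1.3]{EG}. The fibre of an $S$--module $M$ at $p=(t,c)\in\C^2$ is denoted $M(p)$. Thus $\bH(0)=B\ast W$. We set $H_c=\bH(1,c)$; rescaling the $y_i$ identifies $\bH(t,c)$ with $H_{c/t}$ when $t\neq0$. Our $H_c$ is the algebra of \cite{gordon} twisted by $\ep$, so $e$ takes the place of the sign idempotent.

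\subsection{}
Give $x_i$ \textit{weight} $1$, $y_i$ weight $-1$, and $W$ and $S$ weight $0$. Unless stated otherwise, ``graded'' refers to weight. There is also a grading by \textit{degree}, in which $x_i,y_i$ have degree $1$ and $\bt,\bc$ have degree $2$. The elements
$$\bh=\sum_ix_iy_i+\frac n2\bt+\bc z,\qquad\mathbf x^2=\sum_ix_i^2,\qquad\mathbf y^2=\sum_iy_i^2$$
commute with $W$ and satisfy
\begin{equation}\label{sl2}
[\bh,x_i]=\bt x_i,\quad[\bh,y_i]=-\bt y_i,\quad[\mathbf y^2,x_i]=2\bt y_i,\quad[\mathbf y^2,\mathbf x^2]=4\bt\bh.
\end{equation}
In particular $\bh$ has trace zero on $eM$ for every finite dimensional $H_c$--module $M$.

Let $\dagger$ be the anti--automorphism exchanging $x_i$ with $y_i$ and inverting the elements of $W$. It makes the graded dual $M^\vee$ of a graded module into a module.

\subsection{Category $\cO_c$}\label{facts}
Let $\cO_c$ be the category of finitely generated $H_c$--modules on which the $y_i$ are locally nilpotent. Its objects are graded by the generalised eigenspaces of $\bh$. It is a highest weight category, whose standard modules are $H_c\otimes_{\C[\h^*]\ast W}\tau=\C[\h]\otimes\tau$ for irreducible $\tau$, and $M\mapsto M^\vee$ is a duality fixing the simple objects, \cite{GGOR}. Call $c$ \textit{regular} if all standard modules are simple. We shall use four known results.

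\begin{enumerate}
\item[(F1)] If $c$ is not regular then $c\notin\mathbb Z$ and $dc\in\mathbb Z$ for some degree $d$ of $W$, \cite{DJO}, \cite[Sections 2 and 3]{BEG}. As $d\leq h$, such a $c$ is a rational number at distance at least $1/h$ from $\mathbb Z$.
\item[(F2)] If a simple object of $\cO_c$ is not a torsion $\C[\h]$--module, its projective cover is tilting, \cite[Proposition 5.21]{GGOR}. This cover is therefore isomorphic to its dual.
\item[(F3)] Let $M\in\cO_c$, let $b\in\h$ have stabiliser $W'$, and put $\h'=\h/\h^{W'}$. There is an object $M'$ of category $\cO_c$ for $(W',\h')$ such that the completion of $M$ at $b$ is isomorphic to the completion of $M'\otimes\C[\h^{W'}]$ at $0$, as a $W'$--equivariant module over formal power series, \cite[Section 3]{BE}.
\item[(F4)] If $c=1+1/h$ then $eM\neq0$ for every non--zero finite dimensional $H_c$--module $M$. The ring $R_W$ is a graded quotient of $D_W$ with character (\ref{char}). See \cite{gordon}, and also \cite{BEG2}.
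\end{enumerate}

\subsection{}\label{P}
Our main object is the graded $\bH$--module
$$P=\bH e/\bH e\,\m_y=\bH\otimes_{\C[\h^*]\ast W}\C[\h^*]^{co W}.$$
It is free of finite rank over $S\otimes\C[\h]$, each weight space is free of finite rank over $S$, and $P(0)=B/\m_yB$. Right multiplication by $\bh$ induces an endomorphism $\eta$ of $P$. In weight $m$ we have $\eta=\bh-m\bt$.

For integers $j,\sigma$ consider the linear form
$$a=\Big(j+\frac n2\Big)\bt+\sigma\bc.$$
Let $\tau_a$ be the $\sigma$--eigenspace of $z$ in the degree $j$ part of $\C[\h^*]^{co W}$, and let $\cA$ be the finite set of forms $a$ with $\tau_a\neq0$. Put $M_a=\bH\otimes_{\C[\h^*]\ast W}\tau_a$, where $\tau_a$ has weight $-j$ and is killed by the $y_i$. On the weight $m$ part of $M_a$ the element $\bh$ acts as $m\bt+a$.

For $T\subseteq\cA$ set $P_T=\ker\prod_{b\in T}(\eta-b)$. A total order on $\cA$ gives a filtration of $P$ with \textit{layers} $P_{\geq a}/P_{>a}$. Fix an irrational number $\gamma$ with $0<\gamma<1/(2N)$. The \textit{initial order} compares forms by their values at $(1,\gamma)$, and the \textit{final order} by their values at $(1,1-\gamma)$.

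The initial order is lexicographic in $(j,\sigma)$. Filtering $\C[\h^*]^{co W}$ in this order and inducing, we obtain a filtration of $P$ with factors $M_a$, on which $\eta$ acts as $a$. Hence $P_\cA=P$, and since the $M_a$ are free over $S$ they are the layers for the initial order.

\subsection{Shifting}\label{shift}
The next lemma is the form in which we need the shift isomorphism. Its proof does not use the irreducibility of $W$.
\begin{lem}
\begin{enumerate}
\item If $\sigma$ is an eigenvalue of $z$ on the polynomials of degree $j$ on $\h$, then $j+\sigma\geq0$.
\item After inverting $\delta$, the layers of $P$ for the final order are flat over $S$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal D$ be the $S$--algebra of differential operators generated by $\C[\hr]=\C[\h][\delta^{-1}]$ and the $\bt\partial_i$. The Dunkl operators
$$y_i\longmapsto\bt\partial_i-\bc\sum_{\alpha\in R_+}\frac{\alpha_i}{\alpha}s_\alpha$$
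identify $\bH[\delta^{-1}]$ with $\mathcal D\ast W$, \cite[Section 4]{EG}. For $f\in\C[\h^*]^W$ write $fe=K_fe$ with $K_f\in\mathcal D$. Then $P[\delta^{-1}]=\mathcal D/\sum_{f\in\m_y}\mathcal DK_f$, and $\eta$ is right multiplication by $\bt(\sum x_i\partial_i+n/2)$.

Let $\iota$ be the involution $\bc\mapsto\bt-\bc$ of $S$, extended to $\mathcal D$. It fixes the Calogero--Moser operator
$$K_{\mathbf y^2}=\bt^2\sum_i\partial_i^2-\bc(\bc-\bt)\sum_{\alpha\in R_+}\frac2{\alpha^2}.$$
If $f$ is homogeneous of degree $r$, then (\ref{sl2}) gives $(\operatorname{ad}\mathbf y^2)^rf(x)=r!\,(2\bt)^rf(y)$. So $\iota$ fixes every $K_f$, and induces a semilinear automorphism of $P[\delta^{-1}]$ commuting with $\eta$.

It follows that $\iota$ permutes $\cA$. Since $\iota(a)=(j+\sigma+n/2)\bt-\sigma\bc$, we obtain (1) for the coinvariant ring, and hence for the polynomial ring. Moreover $\iota$ exchanges the initial and final orders, which gives (2).
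\end{proof}

\subsection{}\label{selfdual}
\begin{lem}
Suppose $0<c<1$. Then every direct summand of $P(1,c)$ is isomorphic to its dual.
\end{lem}
\begin{proof}
Let $W'\neq1$ be a parabolic subgroup, possibly $W$, with Cherednik algebra $H'$ and trivial idempotent $e'$. The eigenvalues of $\bh$ on the invariants of a standard $H'$--module have the form
$$\tfrac12\dim\h'+j+c\sigma=\tfrac12\dim\h'+(1-c)j+c(j+\sigma),$$
and are positive by Lemma \ref{shift}(1). A finite dimensional $e'H'e'$--module $U$ is the space of invariants of the finite dimensional module $H'e'\otimes_{e'H'e'}U$, which lies in category $\cO_c$. As $\bh$ has trace zero on $U$, we must have $U=0$.

We claim that $eM$ is free over $\C[\h]^W$ for every $M\in\cO_c$. Otherwise choose $b\in\h$ lying over the non--free locus, with minimal stabiliser $W'$, and take $M'$ as in (F3). Then $W'\neq1$, and the graded $\C[\h']^{W'}$--module $e'M'$ is not free, but is locally free away from the origin. So one of its local cohomology groups at the origin, of degree less than $\dim\h'$, is non--zero and finite dimensional. Invariant polynomials act locally ad--nilpotently on $e'H'e'$, so the \v{C}ech complex computing this group is a complex of $e'H'e'$--modules. This contradicts the first paragraph.

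Now $\Hom(P(1,c),M)=\{v\in eM:\m_yv=0\}$ is dual to $eM^\vee/\m_xeM^\vee$. By the claim it is an exact functor of $M$, so $P(1,c)$ is projective. Any simple quotient $L$ of $P(1,c)$ has $eL\neq0$, and so by the claim is not torsion. The lemma follows from (F2).
\end{proof}

\section{Stability}
\subsection{}\label{strings}
Throughout this section fix $a=(j+n/2)\bt+\sigma\bc\in\cA$ and an integer $l$. A \textit{string} is a finite dimensional graded $W$--module $E=\bigoplus_{m\leq l}E_m$ equipped with operators $x_i$ of weight $1$ and $y_i$ of weight $-1$, which transform under $W$ like the bases of $\h^*$ and $\h$. Strings are the representations of a quiver whose vertices are pairs consisting of a weight and an irreducible $W$--module. A graded $\bH(p)$--module $M$, finitely generated over $\C[\h]$, gives a string $M_{\leq l}$ on discarding the weights above $l$. This operation is exact. A string has \textit{standard shape} if its underlying graded $W$--module is that of $M_a(0)_{\leq l}$.

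We say that $E$ \textit{satisfies the relations at} $p=(t,c)$ if the $x_i$ commute, the $y_i$ commute, and
\begin{align}
[y_i,x_k]&=t\delta_{ik}+c\sum_{\alpha\in R_+}\alpha_i\alpha_ks_\alpha&&\text{on $E_m$ for $m<l$},\label{rel1}\\
\sum_ix_iy_i&=(m+j)t+c(\sigma-z)&&\text{on $E_m$ for $m\leq l$}.\label{rel2}
\end{align}
The second equation says that $\bh=mt+a(p)$ on $E_m$. Define
$$\vartheta_p=\begin{cases}nt+2cz&\text{on $E_m$ for $m<l$},\\ -(l+j)t-c(\sigma-z)&\text{on $E_l$},\end{cases}\qquad\theta_p(E)=\tr(\vartheta_p,E).$$
The number $\theta_p(E)$ is linear in $p$ and depends only on the graded character of $E$. If $E$ satisfies the relations at $p$ then $\vartheta_p=\sum[y_i,x_i]$, so
\begin{equation}\label{vanish}
\theta_p(E')=0\quad\text{for every substring $E'\subseteq E$}.
\end{equation}
Applying this to $M_a(p)_{\leq l}$ shows that every $\theta_p$ vanishes on strings of standard shape.

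\subsection{}\label{king}
For real $c$ write $\vartheta_c=\vartheta_{(1,c)}$ and $\theta_c=\theta_{(1,c)}$. A string $E$ with $\theta_c(E)=0$ is \textit{$c$--semistable} if $\theta_c\leq0$ on its substrings, or equivalently if $\theta_c\geq0$ on its quotients. The $c$--semistable strings form an abelian category of finite length. Its simple objects are called \textit{stable}, and its semisimple objects \textit{polystable}.

A \textit{metric} on a string is a $W$--invariant positive definite Hermitian form for which the weight spaces are orthogonal. Given a metric, put
$$\mu=\sum_i\big([x_i^*,x_i]+[y_i^*,y_i]\big).$$
Let $\mathcal V$ be the vector space of all string structures on the standard shape, and let $G$ be the automorphism group of the underlying graded $W$--module. For rational $c$, King's theorems, \cite{king}, give the following.
\begin{enumerate}
\item[(K1)] The $c$--semistable points of $\mathcal V$ are the semistable points, in the sense of geometric invariant theory, for a character of $G$. The orbit closure of such a point contains the direct sum of its stable composition factors.
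\item[(K2)] A string is $c$--polystable if and only if it has a metric with $\mu=\vartheta_c$.
\item[(K3)] Two isomorphic strings, each with a metric for which $\mu=0$, are isometrically isomorphic.
\end{enumerate}

\subsection{Rotation}\label{rotation}
The following lemma is the heart of the paper.
\begin{lem}
Let $c$ be real. Let $(E,X_i,Y_i)$ be a string of standard shape satisfying the relations at $p=0$, with a metric for which $\mu=\vartheta_c$. Then the operators
$$x_i=X_i-Y_i^*,\qquad y_i=Y_i+X_i^*$$
satisfy the relations at $(1,c)$, and the string they define has $\mu=0$.
\end{lem}
\begin{proof}
The relations at $0$ imply that $\sum X_iY_i=0=\sum Y_iX_i$ on all of $E$. The value of $\mu$ for the new string is $2\sum([X_i,Y_i]+[X_i,Y_i]^*)$, which is therefore zero.

Write $\tr_m$ and $\|\cdot\|_m$ for the trace and the Hilbert--Schmidt norm of an operator restricted to $E_m$. Unmarked sums are over all indices $i,k$ which appear. Set
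$$U_{ik}=X_i^*X_k-Y_iY_k^*,\qquad D_{ik}=X_kX_i^*-Y_k^*Y_i,$$
$$u_1=\sum X_i^*X_i,\quad u_2=\sum Y_iY_i^*,\quad d_1=\sum X_iX_i^*,\quad d_2=\sum Y_i^*Y_i,$$
and $u=u_1-u_2$, $d=d_1-d_2$. Then $u-d=\vartheta_c$ and $\sum x_iy_i=d$. Fix $m<l$. On $E_m$ we have $[y_i,x_k]=U_{ik}-D_{ik}$.

Since $Y_iX_k=X_kY_i$ on $E_m$, the number $\rho=\sum\|Y_iX_k\|_m^2$ equals both $\tr_{m+1}(d_1d_2)$ and $\tr_{m-1}(u_1u_2)$. When $\sum\|U_{ik}\|^2_m$ and $\sum\|D_{ik}\|_m^2$ are expanded, the mixed terms contain $\sum X_iY_i$, $\sum Y_iX_i$ or their adjoints, and so vanish. Hence
\begin{align*}
\sum\|U_{ik}\|_m^2&=\tr_{m+1}(d_1^2+d_2^2)=\tr_{m+1}(d^2)+2\rho,\\
\sum\|D_{ik}\|_m^2&=\tr_{m-1}(u_1^2+u_2^2)=\tr_{m-1}(u^2)+2\rho.
\end{align*}
Put $\kappa=\sum\tr_m(X_k^*X_iY_k^*Y_i+Y_kY_i^*X_kX_i^*)$. As the $X_i$ commute and the $Y_i$ commute,
$$\sum\tr_m(U_{ik}^*D_{ik})=\tr_m(u_1d_1+u_2d_2)-\kappa.$$
Next, $[x_i,x_k]=J_{ki}-J_{ik}$, where $J_{ik}=X_iY_k^*+Y_i^*X_k$. We find
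$$\sum\|J_{ik}\|^2_{m-1}=\tr_m(u_1d_2+u_2d_1),\qquad\sum\tr_{m-1}(J_{ik}^*J_{ki})=\kappa+2\rho,$$
so that $\sum\|[x_i,x_k]\|_{m-1}^2=2\tr_m(u_1d_2+u_2d_1)-2\kappa-4\rho$. On combining these formulae $\kappa$ and $\rho$ cancel, leaving
\begin{equation}\label{quartic}
\sum\|[y_i,x_k]\|_m^2+\sum\|[x_i,x_k]\|^2_{m-1}=\tr_{m+1}(d^2)+\tr_{m-1}(u^2)-2\tr_m(ud).
\end{equation}

Let $C_{ik}=\delta_{ik}+c\sum_\alpha\alpha_i\alpha_ks_\alpha$. For a given root choose an orthonormal basis whose first vector is proportional to $\alpha$. Then $s_\alpha$ anticommutes with $X_1,Y_1$ and commutes with the other $X_i,Y_i$. For any weight $m'$ this gives
$$\sum\alpha_i\alpha_k\tr_{m'}(U_{ik}s_\alpha)=\tr_{m'}(us_\alpha)-\tr_{m'+1}(ds_\alpha)=-\sum\alpha_i\alpha_k\tr_{m'+1}(D_{ik}s_\alpha).$$
Summing over the roots,
\begin{equation}\label{cross}
\sum\tr_m([y_i,x_k]C_{ik})=\tr_m\big((u-d)(1+cz)\big)+c\tr_{m-1}(uz)-c\tr_{m+1}(dz).
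\end{equation}

Write $\equiv$ for equality up to adding a polynomial in $c$ which does not depend on the operators $X_i,Y_i$ or on the metric. Put $u'=u-cz$ and $d'=d+cz$. The hypothesis $\mu=\vartheta_c$ says that $u'-d'=n$ in weights below $l$, and that $d'=l+j+c\sigma$ in weight $l$. So (\ref{quartic}) and (\ref{cross}) yield
\begin{multline*}
\sum\|[y_i,x_k]-C_{ik}\|_m^2+\sum\|[x_i,x_k]\|^2_{m-1}\\
\equiv\tr_{m+1}(d'^2)-\tr_m(d'^2)+\tr_{m-1}(u'^2)-\tr_m(u'^2).
\end{multline*}
The sum of the right hand sides over all $m<l$ is $\tr_l(d'^2)-\tr_{l-1}(u'^2)\equiv-\tr_{l-1}(u'^2)$. Moreover $\tr_{l-1}(u)=\tr_l(d)\equiv0$. Thus, with $\lambda=l-1+j+c\sigma+n$,
\begin{equation}\label{defect}
\sum_{m<l}\Big(\sum\|[y_i,x_k]-C_{ik}\|_m^2+\sum\|[x_i,x_k]\|^2_{m-1}\Big)+\|u'-\lambda\|_{l-1}^2=\Phi(c)
\end{equation}
for a polynomial $\Phi$ depending only on $a$ and $l$.

We evaluate $\Phi$ on an example. For small real $c$ the contravariant form on $M_a(1,c)_{\leq l}$ is a metric, because it is one at $c=0$. Take $X_i$ to be multiplication by $x_i$, and $Y_i=0$. Then $X_i^*$ is the action of $y_i$, the hypotheses of the lemma hold, and the left hand side of (\ref{defect}) vanishes. Therefore $\Phi$ is identically zero.

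Returning to $E$, we conclude that (\ref{rel1}) holds and that the $x_i$ commute. So do the $y_i$, since $[y_i,y_k]=[x_i,x_k]^*$. Finally $u'=\lambda$ on $E_{l-1}$, which says that (\ref{rel2}) holds in weight $l-1$ as well as in weight $l$. Hence $E_{\leq l-1}$ satisfies the hypotheses with $l-1$ in place of $l$, and (\ref{rel2}) follows in all weights by descending induction.
\end{proof}

\subsection{}\label{unique}
\begin{lem}
Let $c$ be rational and regular. Up to isomorphism there is at most one $c$--polystable string of standard shape satisfying the relations at $0$.
\end{lem}
\begin{proof}
Give such a string a metric as in (K2), and let $E'$ be the rotated string of Lemma \ref{rotation}. Identifying its lowest weight space with $\tau_a$ gives a morphism $M_a(1,c)_{\leq l}\to E'$. As $c$ is regular, any non--zero substring of the source meets the lowest weight space. So the morphism is injective, and by counting dimensions it is an isomorphism. By (K3), $E'$ is determined up to isometry. The original operators are recovered as $X_i=\frac12(x_i+y_i^*)$ and $Y_i=\frac12(y_i-x_i^*)$.
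\end{proof}

\subsection{}\label{origin}
\begin{prop}
Let $c$ be rational and regular. Let $f:\C^2\to\mathcal V$ be a polynomial map such that $f(p)$ satisfies the relations at $p$ for every $p$. If $f(p)$ is $c$--semistable for all $p\neq0$, then so is $f(0)$.
\end{prop}
\begin{proof}
Let $Z\subseteq\C^2\times\mathcal V$ be the closed subvariety of pairs $(p,E)$ with $E$ satisfying the relations at $p$, and let $Z^{ss}$ be its semistable locus. By Lemma \ref{unique} and (K1), the orbit closures of the semistable points over $0$ all contain one polystable orbit. Choose a semi--invariant $\psi$, for a positive power of the character in (K1), which is non--zero on this orbit. (If there are no such points, take $\psi=0$.) Then $\psi$ has no zero on $Z^{ss}$ over $0$.

The zero set of $\psi$ in $Z^{ss}$ is closed and $G$--stable, and $Z^{ss}/\!/G$ is projective over $Z/\!/G$. So the image of this set in $Z/\!/G$ is closed, and it misses the fibre over $0$. Pull it back along $p\mapsto(p,f(p))$. We obtain a closed subset of $\C^2$ which avoids the origin, yet contains every other zero of $\psi\circ f$. A polynomial on $\C^2$ has no isolated zero, so $\psi(f(0))\neq0$.
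\end{proof}

\section{A semistable filtration}
\subsection{}\label{hull}
We now vary $a$ and $l$, and write $\theta^{a,l}$ for the function of Section \ref{strings}. A graded module $M$ is \textit{$(a,c)$--semistable} if $M_{\leq l}$ is semistable for $\theta_c^{a,l}$ for every $l$.

From here on $\cA$ carries the final order, and $L_a=P_{\geq a}/P_{>a}$. The map $\prod_{b>a}(\eta-b)$ embeds $L_a$ in $P$. Define
$$\widehat L_a=\{v\in P:\n^rv\subseteq L_a\text{ for some $r$}\}.$$
This is a submodule of $P$, homogeneous for weight and degree, on which $\eta$ acts as $a$. It agrees with $L_a$ away from the origin of $\C^2$. Since $P/\widehat L_a$ has no $\n$--torsion, each weight space of $\widehat L_a$ has depth two at $\n$. Being graded by degree, these weight spaces and their isotypic components are free over $S$. Over the field of fractions of $S$ both $\widehat L_a$ and $M_a$ become the $a$--eigenspace of $\eta$, so their fibres have the same graded character.

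\subsection{}\label{fibres}
\begin{lem}
Let $p=(t,c)\neq0$. If $t\neq0$ and $c/t\in[1/h,1-1/h]$, then $\widehat L_a(p)\cong M_a(p)^\vee$. Otherwise $\widehat L_a(p)\cong M_a(p)$.
\end{lem}
\begin{proof}
If $t\neq0$ and $c/t$ is regular, the natural map from $M_a(p)$ to $\widehat L_a(p)$ is injective, hence bijective, and $M_a(p)$ is self--dual. So by (F1) we may assume that $p$ lies on the zero set of a non--zero real linear form $\ell$, and that either $t=0$ or $c/t$ is at distance at least $1/h$ from $\mathbb Z$.

Localise $S$ at $p$. Then $P$ splits as a direct sum according to the values at $p$ of the forms in $\cA$. Let $T=\{b\in\cA:b(p)=a(p)\}$ and let $Q=P_T$ be the corresponding summand. The layer at $a$ is a layer of $Q$, and depends only on the order induced on $T$. Differences of elements of $T$ are real multiples of $\ell$. Thus the initial and final orders agree on $T$ if $\ell$ has the same sign at $(1,\gamma)$ and $(1,1-\gamma)$, and are opposite otherwise. In the first case the layer is $M_a$. As $\gamma<1/h$, the second case occurs precisely when $c/t\in[1/h,1-1/h]$.

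In that case Lemma \ref{selfdual} provides a non--degenerate contravariant bilinear form on $Q(p)$. Distinct weight spaces are orthogonal, being generalised eigenspaces of $\bh$. Extend the form by zero to $P(p)$. Contravariant forms on $P$ with orthogonal weight spaces are given by $(ve,v'e)\mapsto\nu(ev^\dagger v'e)$, where $\nu$ is a weight zero functional on the free $S$--module $eP/\m_xeP$, and the same holds for $P(p)$. So our form lifts to the localisation. By Nakayama's lemma the lift is perfect on each weight space of $Q$.

The operator $\eta$ is self--adjoint for this form, so $Q_{\geq a}=Q_{<a}^\perp$ and $Q_{>a}=Q_{\leq a}^\perp$. But $Q_{<a}\subset Q_{\leq a}$ are consecutive steps of the filtration for the initial order, all of whose layers are free. Hence $Q_{\geq a}/Q_{>a}\cong(Q_{\leq a}/Q_{<a})^\vee=M_a^\vee$.
\end{proof}

\subsection{}\label{ss}
\begin{lem}
The module $\widehat L_a(0)$ is $(a,c)$--semistable for every real $c$ with $|c-1|\leq1/h$.
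\end{lem}
\begin{proof}
Fix $l$. By continuity we may take $c$ rational with $|c-1|<1/h$, so that $c$ is regular. The freeness in Section \ref{hull} lets us regard $p\mapsto\widehat L_a(p)_{\leq l}$ as a polynomial map to $\mathcal V$. By Proposition \ref{origin} it is enough to show that $\theta_c(E')\leq0$ for each substring $E'$ of $\widehat L_a(p)_{\leq l}$, where $p=(t',c')\neq0$.

If $t'\neq0$ and $c'/t'$ is regular, then $E'$ is the truncation of the module induced from a subrepresentation of $\tau_a$. Such a module exists at every parameter, so $\theta_c(E')=0$ by (\ref{vanish}).

Otherwise $p$ spans a line defined over $\mathbb R$, and the linear function $q\mapsto\theta_q(E')$ vanishes on this line by (\ref{vanish}). Observe that $M_a(0)_{\leq l}$, on which the $y_i$ act as zero, is semistable for $\theta_{(1,0)}$. This follows from (K2) and the example in the proof of Lemma \ref{rotation}. Therefore $\theta_{(1,0)}\leq0$ on every graded subspace stable under $W$ and the $x_i$, and in particular on substrings of $M_a(p)_{\leq l}$. By duality $\theta_{(1,0)}\geq0$ on substrings of $M_a(p)^\vee_{\leq l}$.

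Now use Lemma \ref{fibres}. If $c'/t'\in[1/h,1-1/h]$, then $\theta_{(1,0)}(E')\geq0$, and the line separates $(1,0)$ from $(1,c)$. In the remaining cases $\theta_{(1,0)}(E')\leq0$, and by (F1) these two points lie strictly on the same side of the line. Either way $\theta_c(E')\leq0$.
\end{proof}

\subsection{}\label{filtration}
\begin{thm}
The graded $B\ast W$--module $B/\m_yB$ has a filtration with factors $E^a$, $a\in\cA$, such that $E^a$ has the graded character of $M_a(0)$, is killed by $\sum x_iy_i$, and is $(a,c)$--semistable whenever $|c-1|\leq1/h$.
\end{thm}
\begin{proof}
It suffices to prove that $L_a=\widehat L_a$ for all $a$. For then the layers are free over $S$, the filtration of $P$ specialises to one of $P(0)$, and Lemma \ref{ss} applies to $E^a=L_a(0)$.

Suppose not, and take $a$ maximal with $F=\widehat L_a/L_a\neq0$. The module $F$ is finitely generated over $S\otimes\C[\h]$, so it is killed by a power of $\n$. It equals the local cohomology group $H^1_\n(L_a)$, so by Lemma \ref{shift}(2) it is also killed by a power of $\delta$. Let $C$ be the last non--zero term of the sequence $F,\n F,\n^2F,\ldots$. Then $C$ is a graded $B\ast W$--module, finitely generated and torsion over $\C[\h]$.

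On the one hand $C$ is a quotient of a direct sum of copies of $\widehat L_a(0)$. On the other hand $C$ lies in
$$\{v\in F:\n v=0\}=\Tor_2^S(F,\C)\cong\Tor_1^S(L_a,\C).$$
The weight spaces of $P_{\geq a}$ are kernels of maps between free $S$--modules, so are free. Hence $\Tor_1^S(L_a,\C)$ embeds in $P_{>a}(0)$, which by the choice of $a$ is filtered by the modules $\widehat L_b(0)$ with $b>a$. All these maps preserve weight.

Choose an \textit{irrational} $c$ with $|c-1|<1/h$. The functions $\theta_c^{a,l}$ and $\theta_c^{b,l}$ differ by a constant multiple of the dimension in weight $l$. So Lemma \ref{ss}, applied to the two descriptions of $C$, gives a constant $K$ such that
\begin{equation}\label{squeeze}
0\leq\theta_c^{a,l}(C_{\leq l})\leq K\dim C_l\qquad\text{for all $l$}.
\end{equation}
The series $f(q)=\sum_m(\dim C_m)q^m$ and $g(q)=\sum_m\tr(z,C_m)q^m$ lie in $\mathbb Q(q)$. Let $r$ be the dimension of the support of $C$. As $q\to1^-$, the functions $(1-q)^rf$ and $(1-q)^rg$ have rational limits $f_0>0$ and $g_0$. By definition
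$$\sum_l\theta^{a,l}_c(C_{\leq l})q^l=\frac q{1-q}(nf+2cg)-qf'-(j+c\sigma)f+cg.$$
Multiply by $(1-q)^{r+1}$ and let $q\to1^-$. By (\ref{squeeze}) the limit is zero, so
$$(n-r)f_0+2cg_0=0.$$
Since $c$ is irrational this forces $r=n$. But $C$ is torsion, a contradiction.
\end{proof}

\section{Diagonal harmonics}
\subsection{}
For a finite dimensional $W$--module $V$ put
$$\phi(V)=N\dim V+(h+1)\tr(z,V).$$
By (\ref{char}) we have $\phi(R_W)=0$. In this notation Theorem \ref{main} reads as follows.
\begin{thm}
Let $I$ be a proper $W$--stable ideal of finite codimension in $B$.
\begin{enumerate}
\item $\phi(B/I)\geq0$.
\item $\phi(B/I)=0$ if and only if $I=I_W$.
\item If the irreducible representation $\chi$ occurs in $I_W/B_+I_W$, then for every real $\xi\in\h$ the element $\sum_{\alpha\in R_+}\alpha(\xi)^2\big(\frac1{h+1}+s_\alpha\big)$ is positive semi--definite on $\chi$.
\end{enumerate}
\end{thm}
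\begin{proof}
Set $c=1+1/h$. On a string which vanishes in weight $l$, the function $\theta_c^{a,l}$ is the trace of $n+2cz$, namely $2\phi/h$.

Suppose first that $V$ is a finite dimensional graded quotient of $B/\m_yB$. Theorem \ref{filtration} induces filtrations on $V$ and on the kernel of the quotient map. Their factors fit into exact sequences
$$0\longrightarrow K^a\longrightarrow E^a\longrightarrow V^a\longrightarrow0.$$
Taking $l$ larger than every weight of $V$, semistability gives $\phi(V^a)\geq0$ for each $a$. Hence $\phi(V)\geq0$.

Next let $V=B/I$ with $I$ homogeneous for both weight and degree. Each $\m_y^iV/\m_y^{i+1}V$ is filtered by graded quotients of shifts of $B/\m_yB$, so $\phi$ is non--negative on each of them, and therefore on $V$. For an arbitrary $I$, take leading forms with respect to degree and then with respect to weight. This produces a bihomogeneous ideal whose quotient is the same $W$--module, and (1) follows.

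We turn to (2). Let $V$ be a non--zero finite dimensional graded quotient of $B/\m_yB$ with $\phi(V)=0$, and take $l$ large. Then $\phi(V^a)=0$ for all $a$, so $V^a$ and $K^a_{\leq l}$ are $c$--semistable. Give each of their stable composition factors a metric as in (K2). The orthogonal sum of all these factors has standard shape and satisfies the relations at $0$. By Lemma \ref{rotation}:
\begin{equation}\label{factors}
\text{the rotation of each stable factor of $V^a$ or $K^a_{\leq l}$ satisfies the relations at $(1,c)$.}
\end{equation}
A factor of $V^a$ vanishes in weight $l$, so its rotation is a finite dimensional $H_c$--module. By (F4) it has non--zero invariants, and $\bh$ has trace zero on them. So it contains an invariant vector on which $\bh$ has a non--positive eigenvalue.

These eigenvalues can be read off from (\ref{rel2}) and the character of $E^a$. On an invariant vector belonging to $\C[\h]_i\otimes\tau_a$ the eigenvalue is
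$$i+\frac n2+c\sigma=(i+\sigma)+\frac{N+\sigma}h.$$
Both summands are non--negative, the first by Lemma \ref{shift}(1). They vanish together only when $\sigma=-N$ and $i=N$. The sign representation occurs once in $\C[\h^*]^{co W}$ and once in $\C[\h]_N$, so in all the $E^a$ together there is only a line of such vectors. Hence $V$ has a single stable factor. In particular $\phi$ is positive on every proper non--zero graded quotient of $V$.

Write $V=B/I$. Since $\phi(B/(I\cap I_W))+\phi(B/(I+I_W))=\phi(V)+\phi(R_W)=0$, part (1) gives $\phi(B/(I\cap I_W))=0$. Applying the last paragraph to $B/(I\cap I_W)$, we find $I=I\cap I_W=I_W$.

Now let $V=B/I$ be bihomogeneous with $\phi(V)=0$. The proof of (1) shows that $\phi(V/\m_yV)=0$, so $V/\m_yV=R_W$. This has only the constants as invariants, so $V^W$ is the image of $\C[\h^*]^W$. Exchanging the $x_i$ with the $y_i$ shows that $V^W$ is also the image of $\C[\h]^W$. Comparing weights gives $V^W=\C$. Thus $\m_yV=0$ and $I=I_W$.

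Finally let $V=B/I$ be arbitrary with $\phi(V)=0$. Passing to leading forms shows that $V\cong R_W$ as a $W$--module. As $V^W=\C$, the support of $V$ is a single orbit, and $V$ is induced from the stabiliser of a point of that orbit. A Coxeter element has non--zero trace by (\ref{char}), and fixes no non--zero vector, so the orbit is the origin. The $W$--stable ideals supported at the origin whose quotients have character (\ref{char}) form a closed subvariety of a Grassmannian. The torus $(\C^*)^2$ which rescales $\h$ and $\h^*$ acts on it, and we have just seen that $I_W$ is its only fixed point. Any other point would have two distinct fixed limits under a generic one--parameter subgroup. So $I=I_W$, and (2) is proved.

For (3) we may assume that $\chi$ is non--trivial. There is a graded surjection from $I_W$ onto a copy of $\chi$ killed by $B_+$. It vanishes on $\m_yB$, so it factors through $I_W/\m_yB$. This module is filtered by the $K^a$ belonging to $V=R_W$. Taking $l$ large, we deduce that some stable factor of some $K^a_{\leq l}$ maps onto $\chi$, in a weight below $l$. The orthogonal complement of the kernel is a copy of $\chi$ killed by all the $X_i^*$ and $Y_i^*$. Let $v$ lie in it, and put $X_\xi=\sum\xi_iX_i$ and $Y_\xi=\sum\xi_iY_i$. By (\ref{factors}) and (\ref{rel1}),
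\begin{align*}
\Big\langle\Big((\xi,\xi)+c\sum_{\alpha\in R_+}\alpha(\xi)^2s_\alpha\Big)v,v\Big\rangle&=\big\langle\big([X_\xi^*,X_\xi]+[Y_\xi^*,Y_\xi]\big)v,v\big\rangle\\
&=\|X_\xi v\|^2+\|Y_\xi v\|^2\geq0.
\end{align*}
Since $(\xi,\xi)=\frac c{h+1}\sum_{\alpha\in R_+}\alpha(\xi)^2$, this is (3).
\end{proof}

\subsection{}\label{typeA}
In type $A$ part (3) determines the ideal completely.
\begin{cor}[Haiman, \cite{haiman2}]
If $W=\mathfrak S_h$ then $D_W=R_W$. In particular $\dim D_W=(h+1)^{h-1}$.
\end{cor}
\begin{proof}
Let $\chi$ be the Specht module of a partition $\lambda$ with $r\geq2$ rows. Let $b$ be the length of its last row, and let $\lambda^-$ be the partition obtained by deleting that row. Choose $\xi$ so that $\alpha(\xi)^2=1$ when $s_\alpha=(i\,k)$ with $i\leq h-b<k$, and $\alpha(\xi)=0$ otherwise. The element in (3) is then
$$\frac{b(h-b)}{h+1}+\sum_{i\leq h-b<k}(i\,k).$$
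The sum here is the sum of all transpositions of $\mathfrak S_h$, less those of $\mathfrak S_{h-b}\times\mathfrak S_b$. By Pieri's rule the restriction of $\chi$ to this subgroup contains the representation labelled by $(\lambda^-,(b))$. The sum of all transpositions acts on a Specht module by the sum of the contents, so on this constituent our element acts by
$$\frac{b(h-b)}{h+1}-b(r-1)<0.$$
Thus no non--trivial representation occurs among the minimal generators of $I_W$. So $I_W$ is generated by invariants, as required.
\end{proof}

\end{document}
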